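\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rn}{\mathbb{R}^N}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Interface Estimates for Degenerate Parabolic Equations\\ of $p$--Laplace and Porous Medium Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider non-negative solutions to degenerate equations of $p$--Laplace and porous medium type, and the time $\tau(x)$ at which their support reaches a point $x$. For equations with merely measurable coefficients we prove a Harnack inequality for $\tau$. It follows that the moving interface is a H\"older graph, and that each of its time slices has dimension at most $N-\eps$. Examples show that the graph need not be Lipschitz and that a slice can be fractal. For the porous medium equation, and for the Cauchy and homogeneous Dirichlet problems for the parabolic $p$--Laplacian, we prove that $\tau$ is locally Lipschitz continuous away from the initial support, in every dimension and with no non-degeneracy or geometric assumption on the data. For porous medium equations with measurable, time-independent coefficients, the interface also depends in a Lipschitz way on the initial datum in $L^1$.

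\medskip\noindent\textbf{AMS Subject Classification (2020):} Primary 35K65, 35R35; Secondary 35K92, 35B65.

\medskip\noindent\textbf{Key Words:} Degenerate parabolic equations, free boundary, Carleson estimate, Harnack inequality, non-degeneracy.
\end{abstract}

\section{Introduction}\label{S:1}

This paper concerns the interface that separates the region where a solution to a degenerate parabolic equation is positive from the region where it vanishes. The two model equations are
\begin{align}
u_t-\dvg(|Du|^{p-2}Du)&=0,\qquad p>2,\label{plap}\\
u_t-\Delta u^m&=0,\qquad m>1.\label{pme}
\end{align}
Let $E\subset\rn$ be open and $E_T=E\times(0,T)$. The class of equations modelled on \eqref{plap} is
\begin{equation}\label{eq}
u_t-\dvg\mathbf A(x,t,u,Du)=0\quad\text{in }E_T,
\end{equation}
with $\mathbf A$ measurable and such that
\begin{equation}\label{str}
\mathbf A(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad |\mathbf A(x,t,u,\xi)|\le C_1|\xi|^{p-1}.
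\end{equation}
The positive numbers $N,p,C_o,C_1$ are the \emph{data}. By a \emph{solution} we mean a non-negative function
\[
u\in C_{\rm loc}\big(0,T;L^2_{\rm loc}(E)\big)\cap L^p_{\rm loc}\big(0,T;W^{1,p}_{\rm loc}(E)\big)
\]
that satisfies \eqref{eq} in the sense of distributions. Solutions are locally bounded and continuous \cite{Di}. The class modelled on \eqref{pme} is described in \S~\ref{S:4}. We write $K_\rho(y)$ for the open cube with center $y$ and edge $2\rho$.

The \emph{interface} and the \emph{arrival time} of $u$ are
\[
\Gamma=E_T\cap\partial\{u>0\},\qquad \tau(x)=\inf\{t\in(0,T):u(x,t)>0\},
\]
with $\tau(x)=T$ if $u(x,\cdot)\equiv0$. We shall use the open sets
\begin{align*}
E_o&=\{x\in E:\ u(\cdot,s)\equiv0\text{ near }x\text{ for some }s\in(0,T)\},\\
E_*&=\{x\in E_o:\ \tau(x)<T\},
\end{align*}
and the slices $\Gamma_t=\{x\in E_*:\tau(x)=t\}$. For a Cauchy problem with a bounded, integrable datum, $E_o$ is the complement of the initial support. The part of $\Gamma$ above $E_o$ is the \emph{moving} interface, and our aim is to determine its regularity. Continuity of $\tau$ means that an interface which has started to move never stops. Lipschitz continuity means that its speed is bounded below.

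For \eqref{pme} with $N=1$, the speed is positive after the waiting time \cite{CF1}. For $N\ge2$, Caffarelli and Friedman \cite{CF2} proved in 1980 that $\tau$ is H\"older continuous outside the initial support. Caffarelli, V\'azquez and Wolanski \cite{CVW} obtained Lipschitz continuity in two situations: outside a ball containing the initial support, and for suitably non-degenerate initial data. Results of the same kind for \eqref{plap} are in \cite{CK,ZY}. Kim and Zhang \cite{KZ}, who allow a drift, derive local non-degeneracy under a directional monotonicity assumption, and Tong and Zhang \cite{TZ} estimate the dimension of the interface for equations with smooth drift and source terms. Non-degeneracy is a basic ingredient of the higher regularity theory, for which we refer to \cite{CW,KKV,LWZ,V}.

To our knowledge, two questions have remained open. The first is whether the H\"older exponent in \cite{CF2} can be taken equal to $1$ for arbitrary data, as happens in the one-phase Stefan problem \cite{Ca}. The second is whether the interface has any regularity when the coefficients are only measurable. In that case one knows that the speed of propagation is finite \cite{ADS}, and how source-type solutions spread \cite{BRVV}. However, the proof in \cite{CF2} depends on the Aronson--B\'enilan inequality \cite{AB} and on explicit barriers, and neither is available.

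We answer both questions. For measurable coefficients, $\tau$ satisfies a Harnack inequality and is H\"older continuous, and every slice $\Gamma_t$ has dimension at most $N-\eps$ (Theorems~\ref{T:harnack}--\ref{T:dim} and \ref{T:pmeholder}). In this generality the exponent cannot be raised to $1$, nor the dimension lowered to $N-1$. For the model equations $\tau$ is locally Lipschitz continuous in $E_*$. In the case of \eqref{pme} this holds for every local solution (Theorem~\ref{T:pmelip}). In the case of \eqref{plap} we use the B\'enilan--Crandall inequality, which is automatic for the Cauchy and homogeneous Dirichlet problems (Theorem~\ref{T:plip}).

The method comes from the Carleson estimate of Avelin, Gianazza and Salsa \cite{AGS} at a fixed lateral boundary, which goes back to \cite{CFMS,Sa} in the linear case. There, a large value of $u$ far from the boundary is excluded because the intrinsic Harnack inequality would carry it forward to a reference point. A large value close to the boundary is excluded because the decay of the oscillation would generate a sequence of ever larger values. The Harnack inequality is applied only starting from a hypothetical large value, so nothing has to be known beforehand about the positivity set. For this reason the argument can be moved to a free boundary.

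We use it in three ways. First, we take a reference point which the interface has not yet reached, and let the finite speed of propagation replace the decay at the boundary. This gives the Harnack inequality for $\tau$. Second, we build the sequence of increasing values for $|\tau-t|$ instead of $u$, and obtain the dimension estimate. Third, we apply the same two-step scheme to the quotient of $Du$ and the generator of the scaling group, two solutions of the linearized equation that were already compared in \cite{CVW}. The quotient can be large only where $u$ is small, and there the diffusion is too weak to bring large values in from the side. We carry this out in integral form, by a De Giorgi iteration on the levels of the quotient. Iterations on a quotient have been used for elliptic boundary Harnack inequalities by De Silva and Savin \cite{DS} and, in a form close to ours, by Hara \cite{Ha}.

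The last section deals with equations of porous medium type. The examples of \cite{AGS} show that two solutions of a degenerate equation need not be comparable near a boundary where they vanish. Theorem~\ref{T:comp} provides a substitute at the interface: one solution lies below a time dilation of the other, by an amount proportional to their distance in $L^1$.

\section{Measurable Coefficients, $p>2$}\label{S:2}

\subsection{Main Results}

Throughout this section $u$ is a solution to \eqref{eq}--\eqref{str}.

\begin{theorem}[Harnack Inequality for the Arrival Time]\label{T:harnack}
There is $\Lambda\ge2$, depending only on the data, with the following property. Let $K_{26\rho}(y)\subset E$, let $0<s\le\tau$ in $K_{2\rho}(y)$, and set $d=\inf_{K_\rho(y)}(\tau-s)$. If
\begin{equation}\label{room}
[s-\Lambda_*d,\,s+\Lambda_*d]\subset(0,T),\qquad\text{where }\Lambda_*=4^{p+1}\Lambda,
\end{equation}
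then
\[
\sup_{K_{2\rho}(y)}(\tau-s)\le\Lambda\inf_{K_\rho(y)}(\tau-s).
\]
\end{theorem}

\begin{theorem}[H\"older Continuity]\label{T:holder}
The function $\tau$ is continuous in $E_o$, and locally H\"older continuous in $E_*$ with an exponent $\alpha$ that depends only on the data. The interface consists of the graph of $\tau$ over $E_*$, and of the vertical segments $\{(x,t)\in E_T:t\le\tau(x)\}$ with $x\in E\setminus E_o$.
\end{theorem}

Thus the interface can rest at a point only if it has been there from the beginning.

\begin{corollary}[Non-degeneracy]\label{C:nondeg}
Let $\tau$ be H\"older continuous with exponent $\alpha\in(0,1]$ near $x_o\in E_*$. Then there is $c_*>0$ such that, in a neighbourhood of $(x_o,\tau(x_o))$,
\[
u(x,t)^{p-2}\ge c_*\,(t-\tau(x))_+^{\frac p\alpha-1}.
\]
\end{corollary}

A level set of a H\"older continuous function may have positive measure. The next result excludes this for $\tau$.

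\begin{theorem}[Dimension of the Slices]\label{T:dim}
There is $\eps>0$, depending only on the data, such that $\Gamma_t$ has Hausdorff dimension at most $N-\eps$ for every $t\in(0,T)$.
\end{theorem}

Apart from the values of $\alpha$ and $\eps$, these results cannot be improved.

\begin{proposition}\label{P:ex}
Consider equations $u_t=\dvg(|Du|^{p-2}a(x,t)Du)$, with $a$ a measurable, symmetric, bounded and uniformly elliptic matrix.
\begin{itemize}
\item[\rm(i)] For $N=1$ and every $\alpha\in(0,1)$, one such equation has a solution with $0\in E_*$ and $\tau(x)=\tau(0)-x^\alpha$ for small $x>0$.
\item[\rm(ii)] For $N=2$, one such equation has a solution for which some $\Gamma_t$ has Hausdorff dimension larger than $1$.
\end{itemize}
\end{proposition}

Examples in higher dimensions are obtained by adding dummy variables.

\subsection{The Harnack Inequality and the Speed of Propagation}

We rely on the intrinsic Harnack inequality of \cite{DGV1}; see also \cite[Chapter~5]{DGV2}.

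\begin{theorem}\label{T:DGV}
There are $c,\gamma>0$, depending only on the data, with the following property. Let $u(x_1,t_1)>0$ and $\theta=(c/u(x_1,t_1))^{p-2}$. If $K_{4r}(x_1)\times[t_1-\theta(4r)^p,t_1+\theta(4r)^p]\subset E_T$, then
\[
u(x_1,t_1)\le\gamma\inf_{K_r(x_1)}u(\cdot,t_1+\theta r^p).
\]
\end{theorem}

\begin{lemma}\label{L:ret}
$\{u>0\}=\{(x,t)\in E_T:t>\tau(x)\}$.
\end{lemma}

\begin{proof}
Let $S=\{x\}\times[t',t'']\subset E_T$. At a point $(x,t)\in S$ where $u>0$, choose $r$ so that $\theta r^p=h$. Since $u$ is bounded on $S$, Theorem~\ref{T:DGV} applies for all $h\le h_o$, with $h_o>0$ independent of the point. It gives $u(x,t+h)>0$. Hence $u(x,t')>0$ implies $u(x,t'')>0$. Finally, if $0<\tau(x)<T$, then $u(x,\tau(x))=0$ by continuity.
\end{proof}

We recall two standard facts from \cite[Chapter~I]{Di}. If $q>1$ and $f$ vanishes on the lateral boundary of a cylinder, then
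\begin{equation}\label{emb}
\iint|f|^{q(1+\frac qN)}\le C(N,q)\Big(\sup_t\int|f|^q+\iint|Df|^q\Big)^{1+\frac qN}.
\end{equation}
Moreover, for $C,\delta>0$, $B>1$ and $Y_n\ge0$,
\begin{equation}\label{fast}
Y_{n+1}\le CB^nY_n^{1+\delta}\ \text{ and }\ Y_0\le C^{-1/\delta}B^{-1/\delta^2}\quad\Longrightarrow\quad Y_n\to0.
\end{equation}
The next lemma is a scale-invariant form of the finite speed of propagation, proved by the usual energy method (compare \cite{ADS}).

\begin{lemma}\label{L:fs}
There is $\nu\in(0,1)$, depending only on the data, with the following property. Let $\overline{K_{2\rho}(y)}\times[s,s+d]\subset E_T$. Assume that $u\le\omega$ in this cylinder, that $u(\cdot,s)=0$ in $K_{2\rho}(y)$, and that $\omega^{p-2}d\le\nu\rho^p$. Then $u=0$ in $K_\rho(y)\times[s,s+d]$.
\end{lemma}

\begin{proof}
The function $\omega^{-1}u(y+\rho x,s+\omega^{2-p}\rho^pt)$ solves an equation with the same data. So we may take $y=0$, $s=0$, $\rho=\omega=1$ and $d\le\nu$. Let $r_n=1+2^{-n}$, $Q_n=K_{r_n}\times(0,d)$ and $Y_n=\iint_{Q_n}u^p$. Let $\zeta(x)$ be a cutoff function in $K_{r_n}$, equal to $1$ in $K_{r_{n+1}}$, with $|D\zeta|\le C2^n$. Testing with $u\zeta^p$ gives
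\[
\sup_t\int u^2\zeta^p+\iint|D(u\zeta)|^p\le C2^{np}Y_n.
\]
Since $(u\zeta)^p\le u^2\zeta^p$, this inequality and \eqref{emb} yield
\[
\iint_{Q_{n+1}}u^2\le C2^{np}Y_n,\qquad \iint_{Q_{n+1}}u^{p(1+\frac pN)}\le C(2^{np}Y_n)^{1+\frac pN}.
\]
As $2<p<p(1+\frac pN)$, H\"older's inequality gives $Y_{n+1}\le C(2^{np}Y_n)^{1+\delta}$ with $\delta=\delta(N,p)>0$. Since $Y_0\le4^N\nu$, the conclusion follows from \eqref{fast} if $\nu$ is small.
\end{proof}

\subsection{Proofs of Theorems~\ref{T:harnack}--\ref{T:dim}}

\subsubsection{\textit{A Carleson Estimate at the Interface}}

Set $\Lambda=1+4^pc^{p-2}/\nu$. By decreasing $\nu$, we may assume $\Lambda\ge2$. In the following lemma the value of $u$ at one point controls $u$ in a whole box lying below it.

\begin{lemma}\label{L:carl}
Let $K_{26\rho}(y)\subset E$, let $s$ and $d>0$ satisfy \eqref{room}, and let $u(\cdot,s)=0$ in $K_{2\rho}(y)$. Define $\omega$ by $\omega^{p-2}d=\nu\rho^p$. If
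\[
u(z,s+\Lambda d)<\omega/\gamma\qquad\text{for some }z\in K_{2\rho}(y),
\]
then $u<\omega$ in $K_{2\rho}(y)\times[s,s+d]$, and $u=0$ in $K_\rho(y)\times[s,s+d]$.
\end{lemma}

\begin{proof}
Suppose that the first conclusion fails. Since $u$ is continuous and vanishes at time $s$, there is $(x_1,t_1)\in K_{2\rho}(y)\times[s,s+d]$ with $u(x_1,t_1)=\omega$. Let $\theta=(c/\omega)^{p-2}$, and define $r$ by $t_1+\theta r^p=s+\Lambda d$. Then
\[
r^p=\frac{s+\Lambda d-t_1}{(\Lambda-1)d}\,(4\rho)^p\in\big[(4\rho)^p,2(4\rho)^p\big],
\]
so that $4\rho\le r\le6\rho$. Hence $z\in K_r(x_1)$ and $K_{4r}(x_1)\subset K_{26\rho}(y)$. Moreover $\theta(4r)^p\le4^p\Lambda d$. By \eqref{room}, Theorem~\ref{T:DGV} applies, and gives $u(z,s+\Lambda d)\ge\omega/\gamma$. This is a contradiction. The second conclusion now follows from Lemma~\ref{L:fs}.
\end{proof}

\subsubsection{\textit{Proof of Theorem~\ref{T:harnack}}}

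We have $u(\cdot,s)=0$ in $K_{2\rho}(y)$. Let $d'>d$ be so close to $d$ that \eqref{room} holds for $d'$. If $\tau(z)>s+\Lambda d'$ for some $z\in K_{2\rho}(y)$, then $u(z,s+\Lambda d')=0$. Lemma~\ref{L:carl} then gives $\tau\ge s+d'$ in $K_\rho(y)$, against the definition of $d$. Thus $\tau\le s+\Lambda d'$ in $K_{2\rho}(y)$, and we let $d'\downarrow d$.\qed

\subsubsection{\textit{Proof of Theorem~\ref{T:holder}}}

Let $x_o\in E_o$ and $s(\rho)=\inf_{K_\rho(x_o)}\tau$. As $\rho\downarrow0$, $s(\rho)$ increases to a limit $s_*\in(0,T]$. If $s_*=T$, then $\tau$ is continuous at $x_o$. Otherwise, since $s(\rho)-s(2\rho)\to0$, Theorem~\ref{T:harnack} applies with $s=s(2\rho)$ for all small $\rho$. It gives
\[
\osc_{K_{2\rho}(x_o)}\tau\le\Lambda\big(s(\rho)-s(2\rho)\big)\to0.
\]
Hence $\tau$ is continuous in $E_o$.

Now let $x_o\in E_*$, $t_o=\tau(x_o)$ and $\eta=\min\{t_o,T-t_o\}/(4\Lambda_*)$. Fix $R$ such that
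\begin{equation}\label{R}
K_{27R}(x_o)\subset E_*\qquad\text{and}\qquad|\tau-t_o|\le\eta\ \text{ in }K_{27R}(x_o).
\end{equation}
Let $y\in\overline{K_R(x_o)}$, $\rho\le R$ and $s=\inf_{K_{2\rho}(y)}\tau$. The number $d$ in Theorem~\ref{T:harnack} is at most $2\eta$, so \eqref{room} holds, and $d\ge\Lambda^{-1}\osc_{K_{2\rho}(y)}\tau$. Therefore
\begin{equation}\label{osc}
\osc_{K_\rho(y)}\tau\le\osc_{K_{2\rho}(y)}\tau-d\le\Big(1-\frac1\Lambda\Big)\osc_{K_{2\rho}(y)}\tau .
\end{equation}
By iteration, $\tau$ is H\"older continuous in $K_R(x_o)$ with $\alpha=-\log_2(1-1/\Lambda)$.

By Lemma~\ref{L:ret} and the continuity of $\tau$, the part of $\Gamma$ above $E_o$ is the graph of $\tau$ over $E_*$. If $x\in E\setminus E_o$, then every $(x,t)\in E_T$ is in the closure of $\{u>0\}$. Such a point belongs to $\Gamma$ exactly when $u(x,t)=0$, that is, when $t\le\tau(x)$.\qed

\subsubsection{\textit{Proof of Corollary~\ref{C:nondeg}}}

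Assume that $\osc_{K_r(x)}\tau\le Hr^\alpha$ for $x$ near $x_o$ and small $r$. Let $h=t-\tau(x)>0$ be small, and define $\rho$, $s$ and $d$ by
\[
H(2\rho)^\alpha=\frac h{2\Lambda},\qquad s=\inf_{K_{2\rho}(x)}\tau,\qquad t=s+\Lambda d.
\]
Then $\tau(x)-\frac h{2\Lambda}\le s\le\tau(x)$ and $\frac h\Lambda\le d\le\frac{2h}\Lambda$. In particular $s+d>\tau(x)$, so $u(x,s+d)>0$. For small $h$ we may use Lemma~\ref{L:carl} with $y=z=x$. Its conclusion fails, and hence
\[
u(x,t)^{p-2}\ge\gamma^{2-p}\nu\rho^p/d\ge c_*h^{\frac p\alpha-1}.\tag*{\qed}
\]

\subsubsection{\textit{Proof of Theorem~\ref{T:dim}}}

The counting below is related to the mean porosity of \cite{KR}. Fix $x_o\in\Gamma_t$, let $R$ be as in \eqref{R}, and put $Q_0=\overline{K_R(x_o)}$. It suffices to estimate the dimension of $\Gamma_t\cap Q_0$. For a closed cube $Q\subset Q_0$ of edge $\ell$, set
\[
F(Q)=\max_Q|\tau-t|.
\]

\emph{A lower bound.} Let $M$ be the maximum of $u$ on $Q_0\times[t-\eta,t+2\eta]$. Apply Lemma~\ref{L:fs} in $Q$, with $s=\min_Q\tau$ and $d=\min\{\eta,\nu(\ell/4)^pM^{2-p}\}$. It shows that $\tau\ge s+d$ at the center of $Q$. Thus
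\begin{equation}\label{low}
F(Q)\ge d/2\ge c_1\ell^p,
\end{equation}
with $c_1>0$ independent of $Q$.

\emph{An upper bound.} Fix $k=2^i$ such that $(1-1/\Lambda)^i\le\frac14$. Let $n$ be a large multiple of $3k$, and divide $Q$ into $n^N$ closed cubes of edge $r=\ell/n$, its \emph{children}. Suppose that all of them meet $\Gamma_t$. Then, for every $x\in Q$, \eqref{osc} gives
\[
|\tau(x)-t|\le\osc_{K_r(x)}\tau\le\frac14\osc_{K_{kr}(x)}\tau\le\frac12\sup_{K_{kr}(x)}|\tau-t|.
\]
So there is $x'\in\overline{K_{kr}(x)}$ with $|\tau(x')-t|\ge2|\tau(x)-t|$. If we start in the concentric cube of edge $\ell/3$, we can repeat this step $n/(3k)$ times without leaving $Q$. Hence
\begin{equation}\label{up}
F(Q')\le2^{-n/(3k)}F(Q)
\end{equation}
for each of the $(n/3)^N$ children $Q'$ contained in that central cube.

\emph{Counting.} Define $\beta>0$ by $2^{-\beta n/(3k)}=1-(3/n)^N$, so that $\beta\le C(N,k)\,n^{-N-1}$. For every $Q$ we have
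\[
\sum_{\substack{Q'\text{ child of }Q\\ Q'\cap\Gamma_t\ne\emptyset}}F(Q')^\beta\le(n^N-1)F(Q)^\beta.
\]
Indeed, this follows from $F(Q')\le F(Q)$ if some child misses $\Gamma_t$, and from \eqref{up} and the choice of $\beta$ otherwise. We iterate this inequality starting from $Q_0$, and use \eqref{low}. The number of cubes of the $j$-th generation that meet $\Gamma_t$ is then at most
\[
C(n^N-1)^jn^{jp\beta}=Cn^{j(N-\eps)},\qquad \eps=-\frac{\ln(1-n^{-N})}{\ln n}-p\beta,
\]
with $C$ independent of $j$. Since $\eps\ge n^{-N}\big(1/\ln n-pC(N,k)/n\big)$, we can fix $n$, depending only on the data, so that $\eps>0$. These cubes have edge $2Rn^{-j}$, and the theorem follows.\qed

\subsection{Two Counterexamples}\label{S:ex}

We prove Proposition~\ref{P:ex}, working for convenience in the time interval $(-1,1)$. In both cases we choose a coordinate $y\in(0,y_o)$, with $y_o<1$, on an open set $G\subset E$, and we prescribe $\tau=-y$ there. We denote by $J$ the length element of the change of coordinates, so that $|Dy|=1/J$.

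In case (i), let $x=y^{1/\alpha}$, $J=dx/dy$ and $E=(-1,0]\cup G$.

In case (ii), for complex $\lambda$ with $|\lambda|<\frac14$, let $f_\lambda$ be the normalized conformal map from $\{|z|>1\}$ onto the basin of infinity of $z^2+\lambda$. It depends holomorphically on $\lambda$, $f_0$ is the identity, and the boundary of the image is a Jordan curve $\mathcal J_\lambda$ \cite{CG}. By Ruelle's formula \cite{Ru}, $\mathcal J_\lambda$ has Hausdorff dimension $1+|\lambda|^2/(4\ln2)+o(|\lambda|^2)$. Univalence gives $|f_\lambda''/f_\lambda'|\le4/(|z|-1)$, and the Schwarz lemma in the variable $\lambda$ improves this bound to $16|\lambda|/(|z|-1)$. Put $x=f_\lambda(e^{y+i\vartheta})$ and $J=e^y|f_\lambda'|$. Given $\delta>0$, we can choose $\lambda\ne0$ and $y_o$ so small that $\dim\mathcal J_\lambda>1$ and
\begin{equation}\label{J}
|\nabla_{(y,\vartheta)}\ln J|\le\delta/y\qquad\text{for }0<y<y_o.
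\end{equation}
Let $E$ be the union of $G$, the curve $\mathcal J_\lambda$, and the region it encloses.

For $-1<t\le0$, set $\sigma=y+t$, $b=\frac{p-1}{p-2}$ and $e=Dy/|Dy|$. Define in $G$
\[
u=J^{\frac p{p-2}}\sigma_+^{\,b},\qquad \mathbf F=\Big(J^{1-N}\int_0^yJ^Nu_t\,dy'\Big)e,
\]
and let $u$ and $\mathbf F$ vanish in $E\setminus G$. In these coordinates $\dvg(\Phi e)=J^{-N}\partial_y(J^{N-1}\Phi)$. Hence $u_t=\dvg\mathbf F$ in $E\times(-1,0)$.

Consider a point where $\sigma>0$. If $0<\sigma'=y'+t<\sigma$, then $y'/y\ge\sigma'/\sigma$. So the ratio $J(y')/J(y)$ lies between $(\sigma'/\sigma)^{1/\alpha-1}$ and $1$ in case (i), and between $(\sigma'/\sigma)^\delta$ and $(\sigma/\sigma')^\delta$ in case (ii). For small $\delta$ it follows that $|\mathbf F|=\mathbf F\cdot e\approx Ju$, where $\approx$ denotes comparability with constants independent of the point. Next,
\[
Du=\frac u{J\sigma}\Big(b\,e+\frac p{p-2}\,\sigma J\,D\ln J\Big).
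\]
Since $\sigma\le y$, the vector $\sigma JD\ln J$ is a bounded, non-negative multiple of $e$ in case (i), and has length at most $\delta$ in case (ii). Therefore
\[
|Du|\approx Du\cdot e\approx\frac u{J\sigma}=(Ju)^{\frac1{p-1}}.
\]
Thus the vectors $\xi=Du/|Du|$ and $\phi=\mathbf F/|Du|^{p-1}$ satisfy $|\phi|\approx\phi\cdot\xi\approx1$. The symmetric matrix
\[
a=I-\xi\otimes\xi+\frac{\phi\otimes\phi}{\phi\cdot\xi}
\]
is then bounded and uniformly elliptic, and $\mathbf F=|Du|^{p-2}aDu$. Where $u=0$ we put $a=I$.

In both cases $J\le Cy^{-\delta}$. So, for small $\delta$, $Du$ is bounded and $u$ is continuous in $\overline E\times(-1,0]$. For $t>0$ we take $a=I$, and continue $u$ by solving the Cauchy problem for \eqref{plap}, with a non-negative, continuous, compactly supported extension of $u(\cdot,0)$ as datum. We obtain a solution in $E\times(-1,1)$ which vanishes for $t<-y_o$, and has $\tau=-y$ in $G$. By Theorem~\ref{T:holder}, $\tau=0$ at $x=0$ in case (i), and on $\mathcal J_\lambda$ in case (ii).\qed

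\section{The Parabolic $p$--Laplacian}\label{S:3}

\subsection{A Lipschitz Estimate}

In this section $u$ solves \eqref{plap} and $\kappa=1/(p-2)$. We assume that
\begin{equation}\label{BC}
t\mapsto t^\kappa u(x,t)\quad\text{is non-decreasing in }(0,T)\text{ for every }x\in E.
\end{equation}
This is the B\'enilan--Crandall inequality \cite{BC}. It holds for the Cauchy problem and for the homogeneous Dirichlet problem, with any non-negative, integrable initial datum.

\begin{theorem}[Lipschitz Continuity, $p>2$]\label{T:plip}
Let $u$ be a solution to \eqref{plap} in $E_T$ that satisfies \eqref{BC}. Then $\tau$ is locally Lipschitz continuous in $E_*$. Moreover, every point of the moving interface has a neighbourhood where, for some $c_*>0$,
\[
u(x,t)\ge c_*(t-\tau(x))_+^{\frac{p-1}{p-2}}.
\]
\end{theorem}

\begin{remark}
Both assertions are sharp. A plane travelling wave has exactly this growth, and when two such waves meet head-on, $\tau$ has a corner. We do not prove the theorem for local solutions that are not known to satisfy \eqref{BC}.
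\end{remark}

\subsection{Proof of Theorem~\ref{T:plip}}

Let $x_o\in E_*$. Choose $\rho>0$ and $0<s<\tau(x_o)<t_1<T$ such that $\overline{K_{2\rho}}\subset E$ and $u(\cdot,s)=0$ in $K_{2\rho}$, all cubes being centered at $x_o$. In this proof constants may depend on $u$, $\rho$, $s$ and $t_1$.

\subsubsection{\textit{The Linearized Equation}}

The gradient $Du$ is locally H\"older continuous in $E_T$ \cite[Chapter~IX]{Di}; let $\beta\in(0,1)$ be its exponent on $\overline{K_{2\rho}}\times[s,t_1]$. In the open set $\mathcal O=\{Du\ne0\}$ the equation is locally uniformly parabolic, and $u$ is smooth. Consider in $\mathcal O$ the operator
\[
\mathcal Lz=z_t-\dvg(\mathbf aDz),\qquad \mathbf a=|Du|^{p-2}\Big(I+(p-2)\frac{Du\otimes Du}{|Du|^2}\Big).
\]
It annihilates the constants, $u_t$, and the derivative $u_e$ along any unit vector $e$. Moreover $\mathcal Lu=-(p-2)u_t$. Hence the function
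\[
w=(t-s)u_t+\kappa u
\]
satisfies $\mathcal Lw=0$. By \eqref{BC} we have $u_t\ge-\kappa u/t$, and so
\begin{equation}\label{w}
w\ge c_ou\quad\text{in }\mathcal O\cap\{s\le t\le t_1\},\qquad c_o=\kappa s/t_1.
\end{equation}

The diffusion is weak where $u$ is small. Indeed, since $u\ge0$, Taylor's formula in the direction $-Du$ gives $|Du|\le u/r+Cr^\beta$ in $Q_0=K_{3\rho/2}\times(s,t_1)$, for all $0<r\le\rho/2$. Taking $r$ proportional to $u^{1/(1+\beta)}$, we find
\begin{equation}\label{grad}
|Du|^{p-2}\le Cu^\mu\quad\text{in }Q_0,\qquad\mu=\frac{(p-2)\beta}{1+\beta}\in(0,p-2).
\end{equation}

\subsubsection{\textit{A Bound for the Quotient}}

\begin{lemma}\label{L:quot}
There is $L>0$ such that $|Du|\le2Lw$ in $\mathcal O\cap(K_\rho\times(s,t_1))$.
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and $\sigma>0$. The constants below do not depend on $e$, $\sigma$, $L$ or $n$. Let
\[
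L_n=L(2-2^{-n}),\qquad r_n=\rho(1+2^{-n-1}),\qquad Q_n=K_{r_n}\times(s,t_1).
\]
In $\overline{Q_0}$ define $z_n=(u_e-L_nw-\sigma)_+$ on $\mathcal O$ and $z_n=0$ elsewhere, and set
\[
Y_n=\iint_{Q_n}z_n^{2+\mu}.
\]
By \eqref{w}, $z_{n+1}\le z_n\le|Du|$, and $z_n$ is supported in $\overline{Q_0}\cap\{|Du|\ge\sigma\}$. This is a compact subset of $\mathcal O$. Hence $z_n$ is Lipschitz continuous, and it vanishes for $t=s$.

Let $\zeta(x)$ be a cutoff function in $K_{r_n}$, equal to $1$ in $K_{r_{n+1}}$, with $|D\zeta|\le C2^n$. We multiply $\mathcal L(u_e-L_{n+1}w-\sigma)=0$ by $z_{n+1}\zeta^2$ and integrate. Since the eigenvalues of $\mathbf a$ are comparable to $|Du|^{p-2}$, we obtain
\begin{equation}\label{en}
\sup_t\int z_{n+1}^2\zeta^2+\iint|Du|^{p-2}|Dz_{n+1}|^2\zeta^2\le CX_n,
\end{equation}
where
\[
X_n=4^n\iint_{Q_n}|Du|^{p-2}z_{n+1}^2.
\]
At a point where $z_{n+1}>0$, \eqref{w} gives
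\[
z_n\ge(L_{n+1}-L_n)w\ge c_oL2^{-n-1}u.
\]
By \eqref{grad}, $|Du|^{p-2}\le C(2^nz_n/L)^\mu$ at such a point. Therefore
\begin{equation}\label{X}
X_n\le C\,2^{(2+\mu)n}L^{-\mu}Y_n.
\end{equation}

Now let $f=z_{n+1}^{p/2}\zeta$. Since $z_{n+1}\le|Du|\le C$, \eqref{en} implies
\[
\sup_t\int f^2+\iint|Df|^2\le CX_n.
\]
From \eqref{en}, and from \eqref{emb} with $q=2$, we get
\[
\iint_{Q_{n+1}}z_{n+1}^2\le CX_n,\qquad\iint_{Q_{n+1}}z_{n+1}^{p(1+\frac2N)}\le CX_n^{1+\frac2N}.
\]
As $2<2+\mu<p(1+\frac2N)$, H\"older's inequality and \eqref{X} give
\[
Y_{n+1}\le CX_n^{1+\delta}\le CL^{-\mu(1+\delta)}B^nY_n^{1+\delta}
\]
for some $\delta>0$ and $B>1$. Furthermore $Y_0\le\iint_{Q_0}|Du|^{2+\mu}\le C$. By \eqref{fast}, we can choose $L$, independent of $e$ and $\sigma$, so that $Y_n\to0$. Thus $u_e\le2Lw+\sigma$ in $\mathcal O\cap(K_\rho\times(s,t_1))$. Since $e$ and $\sigma$ are arbitrary, the lemma follows.
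\end{proof}

\subsubsection{\textit{End of the Proof}}

Let $U(x,\vartheta)=e^{\kappa\vartheta}u(x,s+e^\vartheta)$, for $x\in K_\rho$ and $\vartheta<\ln(t_1-s)$. By \eqref{BC}, $U$ is non-decreasing in $\vartheta$, so $U_\vartheta$ is a non-negative measure. In the open set where $DU\ne0$, it coincides with $e^{\kappa\vartheta}w$. Hence Lemma~\ref{L:quot} gives $|DU|\le2LU_\vartheta$, in the sense of distributions, in the whole domain of $U$. Since $U$ is continuous,
\[
U(x,\vartheta)\le U(x',\vartheta+2L|x-x'|)
\]
whenever both points are in that domain. By Lemma~\ref{L:ret}, this implies
\[
\tau(x')-s\le e^{2L|x-x'|}(\tau(x)-s)
\]
for all $x,x'$ close to $x_o$. So $\tau$ is Lipschitz continuous near $x_o$. The lower bound for $u$ is Corollary~\ref{C:nondeg} with $\alpha=1$.\qed

\section{The Porous Medium Equation}\label{S:4}

We now consider \eqref{eq} under the structure conditions
\begin{equation}\label{strm}
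\mathbf A\cdot Du\ge mC_ou^{m-1}|Du|^2,\qquad|\mathbf A|\le mC_1u^{m-1}|Du|,\qquad m>1.
\end{equation}
The data are $N,m,C_o,C_1$. A solution is a non-negative, continuous distributional solution with $u^{(m+1)/2}\in L^2_{\rm loc}(0,T;W^{1,2}_{\rm loc}(E))$. In this section $\kappa=1/(m-1)$, and \eqref{BC} is understood with this exponent.

\subsection{Measurable Coefficients}

\begin{theorem}\label{T:pmeholder}
Theorems~\ref{T:harnack}--\ref{T:dim} hold for solutions to \eqref{eq}, \eqref{strm}, with $\Lambda_*=4^3\Lambda$. Corollary~\ref{C:nondeg} holds in the form $u^{m-1}\ge c_*(t-\tau(x))_+^{2/\alpha-1}$.
\end{theorem}

\begin{proof}
The equation entered the proofs only through Theorem~\ref{T:DGV} and Lemma~\ref{L:fs}. We need these statements with $m-1$ in place of the exponent $p-2$, and $2$ in place of the exponent $p$ of the radii. The Harnack inequality in this form is in \cite{DGV1} and \cite[Chapter~5]{DGV2}. For Lemma~\ref{L:fs}, normalize as before and set $Y_n=\iint_{Q_n}u^{m+1}$. Testing with $(u-k)_+\zeta^2$ and letting $k\downarrow0$ gives
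\[
\sup_t\int u^2\zeta^2+\iint\big|D(u^{\frac{m+1}2}\zeta)\big|^2\le C4^nY_n.
\]
Apply \eqref{emb} with $q=2$ to $u^{(m+1)/2}\zeta$, and interpolate between the exponents $2<m+1<(m+1)(1+\frac2N)$. This yields $Y_{n+1}\le C(4^nY_n)^{1+\delta}$ for some $\delta>0$, and we conclude by \eqref{fast}. The rest of the proofs is unchanged.
\end{proof}

\begin{remark}
The construction of \S~\ref{S:ex} also carries over. With $u=(J^2\sigma_+)^{1/(m-1)}$ one finds $|\mathbf F|\approx Ju\approx|Du^m|$, and $u$ solves an equation $u_t=\dvg(a(x,t)Du^m)$.
\end{remark}

\subsection{A Comparison Principle and Lipschitz Estimates}

Let $a(x)$ be a measurable, symmetric matrix with $C_oI\le a\le C_1I$, and consider
\begin{equation}\label{pmea}
u_t=\dvg(a(x)Du^m).
\end{equation}
If $u$ is a solution and $s$ is a fixed time, then so is
\[
u_\lambda(x,t)=\lambda^\kappa u\big(x,s+\lambda(t-s)\big),\qquad\lambda>0.
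\]

\begin{theorem}[Comparison up to a Time Dilation]\label{T:comp}
Let $u$ and $v$ be solutions to \eqref{pmea} in $E_T$, and let $u$ satisfy \eqref{BC}. Let $\overline{K_{2\rho}(y)}\subset E$ and $0<s<t_1<t_2<T$. Assume that $v(\cdot,s)\le u(\cdot,s)$ in $K_{2\rho}(y)$, and that $v\le M$ in $Q=K_{2\rho}(y)\times(s,t_1)$. Set
\[
\eps=\iint_Q(v^m-u^m)_+,\qquad\lambda_o=\min\Big\{2,\frac{t_2-s}{t_1-s}\Big\}.
\]
There is $L$, depending only on the data, $M$, $\rho$, $s$ and $t_2$, such that
\[
v\le u_{1+L\eps}\qquad\text{in }K_\rho(y)\times[s,t_1],
\]
provided that $1+L\eps\le\lambda_o$.
\end{theorem}

No ordering of $u$ and $v$ is required on the lateral boundary of $Q$. The linear dependence on $\eps$ has the following two consequences.

\begin{theorem}[Lipschitz Continuity, $m>1$]\label{T:pmelip}
Let $u$ be any solution to \eqref{pme} in $E_T$. Then $\tau$ is locally Lipschitz continuous in $E_*$. Moreover, every point of the moving interface has a neighbourhood where $u^{m-1}\ge c_*(t-\tau(x))_+$ for some $c_*>0$.
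\end{theorem}

\begin{corollary}[Lipschitz Dependence on the Data]\label{C:stab}
Let $u$ and $v$ be the semigroup solutions of the Cauchy problem for \eqref{pmea}, with integrable data $0\le u_o,v_o\le M$ that vanish in $K_{4\rho}(y)$. For every $t_1>0$, their arrival times satisfy
\[
\big|\min\{\tau_u,t_1\}-\min\{\tau_v,t_1\}\big|\le C\|u_o-v_o\|_{L^1(\rn)}\qquad\text{in }K_\rho(y),
\]
where $C$ depends only on the data, $M$, $\rho$ and $t_1$.
\end{corollary}

\subsection{Proofs of Theorems~\ref{T:comp}--\ref{T:pmelip}}

All cubes are centered at $y$, and constants have the same dependence as $L$.

\subsubsection{\textit{A Reverse H\"older Inequality}}

The proof of the next lemma integrates the equation in time, as in Oleinik's uniqueness proof (see \cite{V}) and in the duality estimate of Pierre and Schmitt \cite{PS}.

\begin{lemma}\label{L:rh}
Let $1\le\lambda\le\lambda_o$, $z=(v-u_\lambda)_+$ and $g=(v^m-u_\lambda^m)_+$. For $\rho\le r<R\le2\rho$, put $Y=\int_s^{t_1}\!\int_{K_R}g$. Then
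\[
\int_s^{t_1}\!\!\int_{K_r}z\le\frac{CY}{(R-r)^{N+2}},\qquad\int_s^{t_1}\!\!\int_{K_r}zg\le\frac{CY^2}{(R-r)^{2N+4}}.
\]
\end{lemma}

\begin{proof}
We start from Kato's inequality
\begin{equation}\label{kato}
z_t\le\dvg(aDg)\qquad\text{in the sense of distributions in }Q.
\end{equation}
It is obtained by doubling the time variable, as in \cite{Ot}. Let $H_\delta(\xi)=\min\{\xi_+/\delta,1\}$, and let $\varphi(x,t,t')\ge0$ be a test function. Use $H_\delta(v^m(x,t)-u_\lambda^m(x,t'))\varphi$ in the equations for $v(x,t)$ and $u_\lambda(x,t')$, integrate in the remaining time variable, and subtract. Since $a$ does not depend on time, the term containing $H_\delta'$ is non-negative. Discarding it and letting $\delta\to0$, we get
\[
\iiint\Big[-(v(t)-u_\lambda(t'))_+(\varphi_t+\varphi_{t'})+aD(v^m(t)-u_\lambda^m(t'))_+\cdot D\varphi\Big]\le0.
\]
Letting $\varphi$ concentrate on $t=t'$ gives \eqref{kato}.

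Since $u_\lambda(\cdot,s)\ge u(\cdot,s)$, we have $z(\cdot,s)=0$. Set $W(x,t)=\int_s^tg(x,t')\,dt'$. Integrating \eqref{kato} in time, we find that for every $t\in[s,t_1]$
\begin{equation}\label{W}
\int z(\cdot,t)\varphi+\int aDW(\cdot,t)\cdot D\varphi\le0\qquad\text{for }0\le\varphi\in W^{1,2}_o(K_{2\rho}).
\end{equation}
In particular $W(\cdot,t)$ is a non-negative sub-solution of a uniformly elliptic equation, and $\int_{K_R}W(\cdot,t)\le Y$. Let $r'=(r+R)/2$ and $r''=(r'+R)/2$. The local maximum principle of De Giorgi and Moser gives $W\le C(R-r)^{-N}Y$ in $K_{r''}$. By Caccioppoli's inequality,
\begin{equation}\label{DW}
\int_{K_{r'}}|DW(\cdot,t)|^2\le\frac{CY^2}{(R-r)^{2N+2}}.
\end{equation}
Let $\zeta(x)$ be a cutoff function in $K_{r'}$, equal to $1$ in $K_r$, with $|D\zeta|\le C/(R-r)$. The first assertion follows from \eqref{DW} and \eqref{W} with $\varphi=\zeta$.

For the second, take $\varphi=g\zeta^2=W_t\zeta^2$ in \eqref{W} and integrate in time. By the symmetry of $a$,
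\[
\iint zg\zeta^2+\frac12\int(aDW\cdot DW)(\cdot,t_1)\,\zeta^2\le2C_1\iint g\zeta\,|DW||D\zeta|.
\]
Since $g^2\le mM^{m-1}zg$, the right-hand side is at most
\[
\frac12\iint zg\zeta^2+C\iint|DW|^2|D\zeta|^2,
\]
and \eqref{DW} concludes the proof.
\end{proof}

\subsubsection{\textit{Proof of Theorem~\ref{T:comp}}}

We may assume $\eps>0$. Let $1\le\lambda<\lambda'\le\lambda_o$ and $t\in[s,t_1]$. Put $\vartheta=s+\lambda(t-s)$ and $\vartheta'=s+\lambda'(t-s)$. By \eqref{BC},
\begin{equation}\label{gap}
u_{\lambda'}\ge\Big(\frac{\lambda'\vartheta}{\lambda\vartheta'}\Big)^\kappa u_\lambda=\Big(1+\frac{(\lambda'-\lambda)s}{\lambda\vartheta'}\Big)^\kappa u_\lambda\ge\big(1+c_o(\lambda'-\lambda)\big)u_\lambda,
\end{equation}
where $c_o\in(0,1)$ depends only on $m$ and $s/t_2$. Define
\[
\lambda_n=1+L\eps(1-2^{-n}),\qquad\delta_n=\lambda_{n+1}-\lambda_n,\qquad Q_n=K_{\rho(1+2^{-n})}\times(s,t_1).
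\]
Let $z_n$ and $g_n$ be the functions of Lemma~\ref{L:rh} for $\lambda=\lambda_n$, and let $Y_n=\iint_{Q_n}g_n$. Thus $Y_0=\eps$.

At a point where $g_{n+1}>0$, \eqref{gap} gives $v>(1+c_o\delta_n)u_{\lambda_n}$, and hence $z_n\ge\frac12c_o\delta_nv$. At such a point
\[
g_n\le mv^{m-1}z_n\le C\delta_n^{1-m}z_n^m.
\]
With $\mu=1-1/m$, it follows that
\[
g_{n+1}\le g_n^{1/m}g_n^\mu\le C\delta_n^{-\mu}z_n^{1-\mu}(z_ng_n)^\mu.
\]
The resulting bound for $g_{n+1}$ is trivially true where $g_{n+1}=0$. By H\"older's inequality and Lemma~\ref{L:rh},
\[
Y_{n+1}\le C\delta_n^{-\mu}\Big(\iint_{Q_{n+1}}z_n\Big)^{1-\mu}\Big(\iint_{Q_{n+1}}z_ng_n\Big)^\mu\le CB^n(L\eps)^{-\mu}Y_n^{1+\mu},
\]
with $B=B(N,m)$, and $C$ independent of $L$ and $\eps$. The numbers $y_n=Y_n/(L\eps)$ therefore satisfy
\[
y_{n+1}\le CB^ny_n^{1+\mu},\qquad y_0=1/L.
\]
Choose $L=C^{1/\mu}B^{1/\mu^2}$. Then $Y_n\to0$ by \eqref{fast}. Since $u_{1+L\eps}\ge u_{\lambda_n}$ for every $n$, the theorem follows.\qed

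\subsubsection{\textit{Proof of Theorem~\ref{T:pmelip}}}

Let $x_o\in E_*$ and $t_o=\tau(x_o)$. We first reduce to the case where \eqref{BC} holds. By the local Aronson--B\'enilan estimate of Lu, Ni, V\'azquez and Villani \cite{LNVV}, a smooth, positive solution to \eqref{pme} in a cylinder satisfies $u_t\ge-Ku$ in any compactly contained cylinder. Here $K$ depends only on $N$, $m$, the two cylinders, and the supremum of $u$. A continuous solution is locally the limit of the smooth, positive solutions with parabolic boundary values $u+1/j$ (see \cite{DK,V}). So the same inequality holds for $u$, in the sense of distributions, near $(x_o,t_o)$.

Hence, if $\delta$ is small and $2\delta K\le\kappa$, the function $(t-t_o+\delta)^\kappa u(x,t)$ is non-decreasing for $|t-t_o|<\delta$ and $x$ near $x_o$. After restricting the cylinder and translating in time, we may assume that \eqref{BC} holds.

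Fix $0<s<t_o<t_1<t_2<T$. By Theorem~\ref{T:pmeholder}, there is $\rho$ such that $\overline{K_{3\rho}(x_o)}\subset E$ and $s<\tau<t_1$ in $K_{3\rho}(x_o)$. For $|h|<\rho$, the function $v(x,t)=u(x+h,t)$ is a solution which vanishes in $K_{2\rho}(x_o)$ at time $s$. Moreover
\[
\eps\le|h|\int_s^{t_1}\!\!\int_{K_{3\rho}(x_o)}|Du^m|.
\]
For small $|h|$, Theorem~\ref{T:comp} gives $u(x+h,t)\le u_\lambda(x,t)$ in $K_\rho(x_o)\times[s,t_1]$, with $\lambda\le1+C|h|$ and $C$ independent of $h$. Letting $t\downarrow\tau(x+h)$, we obtain
\[
\tau(x)-s\le(1+C|h|)\big(\tau(x+h)-s\big)\qquad\text{for }x\in K_\rho(x_o).
\]
Thus $\tau$ is Lipschitz continuous near $x_o$. The lower bound for $u$ follows from Theorem~\ref{T:pmeholder} with $\alpha=1$.\qed

\subsubsection{\textit{Proof of Corollary~\ref{C:stab}}}

Both solutions are bounded by $M$ and satisfy \eqref{BC}, by \cite{BC}. The proof of Lemma~\ref{L:fs} uses the initial condition only in the $L^2$ sense, so it applies from $t=0$. Hence $u$ and $v$ vanish in $K_{2\rho}(y)$ up to the time $s=\nu(2\rho)^2M^{1-m}$, and we may assume $t_1>s$. Take $t_2=2t_1$, so that $\lambda_o=2$. By the $L^1$ contraction property,
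\[
\eps\le mM^{m-1}t_1\|u_o-v_o\|_{L^1(\rn)}.
\]
If $L\eps\le1$, Theorem~\ref{T:comp} gives $\tau_u-s\le(1+L\eps)(\tau_v-s)$ at all points of $K_\rho(y)$ where $\tau_v<t_1$. Therefore
\[
\min\{\tau_u,t_1\}\le\min\{\tau_v,t_1\}+L\eps\,t_1\qquad\text{in }K_\rho(y).
\]
This inequality is trivial if $L\eps>1$. Exchanging $u$ and $v$ completes the proof.\qed

\end{document}
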